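# Sparse polynomials modulo a prime: a quasi-polynomial bound in Waring's problem, and Gauss sums below $p^{1/\log\log p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial with $t$ nonconstant terms that takes at least $p^{\epsilon}$ values on $\mathbb F_p^*$, where $p$ is large. We prove that its value set is an additive basis of order $R^{O(\log R)}$, where $R=2t/\epsilon$. For monomials this replaces the Glibichuk–Konyagin bound $O(4^{1/\epsilon})$ by a quasi-polynomial one. We also obtain cancellation in exponential sums over every multiplicative subgroup of order at least $p^{\exp(-c\sqrt{\log\log p})}$, and in the corresponding sums with sparse polynomials. The previous range, due to Bourgain, was $p^{C/\log\log p}$.

## 1. Introduction

Let $p$ be prime, write $e(x)=e^{2\pi i x}$, and let
$$f(x)=a_0+\sum_{i=1}^t a_ix^{n_i},\qquad a_1,\dots,a_t\in\mathbb F_p^*,\quad 1\le n_1<\dots<n_t<p-1. \tag{1}$$
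Under gcd conditions on the exponents, Shparlinski and Voloch [17] proved that $f$ takes $\gg_t\min\{p^{2/3},p^{4/(3t+4)}\}$ values. The broader question is how well the values of $f$ spread through $\mathbb F_p$, in terms of $t$ rather than the degree. There are two classical measures of this: the number of values needed to represent every residue as a sum (Waring's problem), and the size of $\sum_x e(f(x)/p)$.

### Previous results

To our knowledge, the best bounds are the following.

For a monomial, the nonzero values form a coset of a subgroup $\Gamma\le\mathbb F_p^*$. Write $|\Gamma|=p^\epsilon$.

* Glibichuk and Konyagin [10] proved that $\Gamma$ is a basis of order $O(4^{1/\epsilon})$; see [8] for explicit constants. Konyagin [12] gave the bound $(\log p)^{2+o(1)}$ for $|\Gamma|\ge\log p$, which grows with $p$.
* Bourgain, Glibichuk and Konyagin [7] proved a power saving for exponential sums over $\Gamma$. The best explicit exponent, due to Shkredov [16] (see [13]), is exponentially small in $1/\epsilon$. Cancellation is known for $|\Gamma|\ge p^{C/\log\log p}$, by Bourgain [6].

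For general $t$, Bourgain [5] proved a power saving when $t$ and $\epsilon$ are fixed and all $\gcd(n_i,p-1)$ and $\gcd(n_i-n_j,p-1)$ are at most $p^{1-\epsilon}$. Under stronger gcd conditions, Bhakta and Shparlinski [2] obtained an explicit exponent of size $t^{-(1+o(1))t}$. This gives a basis of order $t^{(1+o(1))t}$.

### New results

Throughout, $0<\epsilon\le1$ and $R=2t/\epsilon$. The letters $c,C$ denote positive absolute constants.

**Theorem 1.** *Let $f$ be as in (1), with $(p-1)/\gcd(n_1,\dots,n_t,p-1)\ge p^\epsilon$ and $\log p\ge R^C$. If $k\ge R^{C\log R}$, then every element of $\mathbb F_p$ equals $f(x_1)+\dots+f(x_k)$ for some $x_1,\dots,x_k\in\mathbb F_p^*$.*

The gcd hypothesis holds whenever $|f(\mathbb F_p^*)|\ge p^\epsilon$. In particular, for large $p$ the value sets studied in [17] are bases of order $t^{O(\log t)}$.

Let $G$ be the product ring $\mathbb F_p^t$, with coordinate maps $\pi_1,\dots,\pi_t$.

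**Theorem 2.** *Let $\Gamma\le G^\times$ be a subgroup on which the $\pi_i$ are pairwise distinct, with $|\pi_i(\Gamma)|\ge p^\epsilon$ for every $i$. If $\log p\ge R^C$ and $k\ge R^{C\log R}$, then every element of $G$ is a sum of $k$ elements of $\Gamma$.*

For $t=1$, this replaces $4^{1/\epsilon}$ by $\exp(O(\log^2(2/\epsilon)))$.

**Theorem 3.** *Let $p$ be sufficiently large, let $f$ be as in (1), and let $t/\epsilon\le\exp(c\sqrt{\log\log p})$. Suppose that*
$$\frac{p-1}{\gcd(n_i,p-1)}\ge p^{\epsilon}\quad\text{for all } i,\qquad \frac{p-1}{\gcd(n_i-n_j,p-1)}\ge e^{\sqrt{\log p}}\quad\text{for } i\ne j .$$
*Then*
$$\Big|\sum_{x\in\mathbb F_p^*}e(f(x)/p)\Big|\le (p-1)\exp(-(\log p)^c).$$
*In particular, if $\Gamma\le\mathbb F_p^*$ and $|\Gamma|\ge p^{\exp(-c\sqrt{\log\log p})}$, then*
$$\max_{a\ne0}\Big|\sum_{x\in\Gamma}e(ax/p)\Big|\le|\Gamma|\exp(-(\log p)^c).$$

The new feature of Theorem 3 is its range. For fixed $t$ and $\epsilon$, the power savings cited above are stronger where they apply. We also do not improve the cardinality bound of [17] itself.

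All three results follow from a sum-product theorem that assumes no group structure. Here $\mathbf H$ is Shannon entropy, with natural logarithms.

**Theorem 4.** *Let $r\ge C$ be an integer, let $s\ge\max(r^3,\log|G|)$, and put $K=\exp(C\log^2r)$. Let $h$ be a random element of $G^\times$ with support $S$, and let $X$ be a random element of $G$. Suppose that for all $a\in\mathbb F_p$, all $i$ and all $j\ne i$,*
$$\mathbf P(\pi_ih=a)\le e^{-s/r},\qquad \mathbf P(\pi_ih=a\,\pi_jh)\le\tfrac12,\qquad \mathbf H(\pi_iX)\ge s/r. \tag{2}$$
*Then there are $k\le K$ and $g_1,\dots,g_k$, each a product of at most $K$ elements of $S\cup S^{-1}$, such that*
$$\mathbf H(g_1X_1+\dots+g_kX_k)\ge\log|G|-s/r,$$
*where the $X_l$ are independent copies of $X$.*

### Method

Earlier arguments gain a fixed power of $|\Gamma|$ each time the number of summands doubles. We do not iterate in this way. The main new step (Sections 3 and 4) shows that a dilate of $X$ by an exponentially large integer adds almost no entropy to a suitable sum with quasi-polynomially many terms. Such dilates allow us to construct an additive approximate subgroup with very small doubling. We make it almost invariant under $S$ (Section 5), and a weak sum-product argument then forces it to be large (Section 6).

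The main step was suggested by Bilu's equidistribution theorem [3]. Its purpose is to exclude configurations resembling the number field examples of [4]. Dobrowolski's theorem was earlier used in this subject by Konyagin [12]. Section 5 uses the entropy minimisation method of Gowers, Green, Manners and Tao [11]. Conditioning to obtain near independence is a standard device, as in [14].

## 2. Entropy

Random variables take values in $G$, and $\log|G|\le s$. Write $A^{(m)}$ for a sum of $m$ independent copies of $A$. For independent copies $A',B'$ of $A,B$, put
$$\rho(A;B)=\mathbf H(A'+B')-\mathbf H(B')=\mathbf I(A';A'+B')\ge0 .$$
We say that $B$ *absorbs* $A$ *at cost* $\rho(A;B)$.

**Lemma 5.**

* **(a)** $\mathbf H(A)\le\mathbf H(B)+\rho(A;B)$. If $B,B'$ are independent, then $\rho(A;B+B')\le\rho(A;B)$. For $\xi\in G$ we have $\rho(\xi A;\xi B)\le\rho(A;B)$, with equality if $\xi$ is a unit.
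* **(b)** $\rho(A;W)\le\rho(A;B)+\rho(B;W)$.
* **(c)** If the $A_i$ are independent, then $\rho(\sum A_i;B)\le\sum\rho(A_i;B)$.
* **(d)** If the $B_i$ are independent and the $A_i$ have any joint law, then $\rho(\sum A_i;\sum B_i)\le\sum\rho(A_i;B_i)$.
* **(e)** For any random variable $Y$, we have $\mathbf E_y\,\rho((A\mid Y=y);B)\le\rho(A;B)$.
* **(f)** If $A_0,\dots,A_j$ are independent, then $\sum_{i<j}\rho(A_i;A_{i+1}+\dots+A_j)\le s$. In particular, $\rho(A;A^{(m)})\le s/m$.

*Proof.* Part (a) follows from $\mathbf H(A'+B')\ge\mathbf H(A)$ and data processing. For independent variables,
$$\rho(A;W)\le\rho(A+B;W)=\rho(A;B+W)+\rho(B;W),$$
which with (a) gives (b) and (c). For (d), take $(A_i)$ independent of $(B_i)$ and apply data processing to
$$\mathbf I\big((A_i)_i;(A_i+B_i)_i\big)=\mathbf H\big((A_i+B_i)_i\big)-\sum_i\mathbf H(B_i)\le\sum_i\rho(A_i;B_i). \tag{3}$$
Part (e) is concavity of entropy. The sum in (f) telescopes, and the last assertion then follows from (a). ∎

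The Ruzsa distance $d[A;B]=\mathbf H(A'-B')-\frac12\mathbf H(A)-\frac12\mathbf H(B)$ is nonnegative, symmetric, and satisfies the triangle inequality. We use two further inequalities from [11, Lemma A.2 and Proposition 4.1], both valid in every abelian group.

The first is the entropic Balog–Szemerédi–Gowers lemma. For jointly distributed $A,B$ and $Z=A+B$,
$$\mathbf E_z\,d[(A\mid Z=z);(B\mid Z=z)]\le3\mathbf I(A;B)+2\mathbf H(Z)-\mathbf H(A)-\mathbf H(B). \tag{4}$$
The second is the fibring inequality. For independent $U,U',V,V'$,
$$d[U+U';V+V']+\mathbf E_{y,z}\,d[(U\mid U+U'=y);(V\mid V+V'=z)]\le d[U;V]+d[U';V']. \tag{5}$$

Define $D(U)=\min_Vd[U;V]$. This is a continuous function of the law of $U$, and is unchanged when $U$ is multiplied by a unit. We have $\rho(-U;U)=\rho(U;-U)=d[U;U]\le2D(U)$, so Lemma 5(b) gives
$$\rho(\pm U;U)\le4D(U). \tag{6}$$

**Lemma 6.** *Let $U,U'$ be independent, and put $U_y=(U\mid U+U'=y)$. For every $W$,*
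$$\begin{aligned}
\mathbf H(U+U')+\mathbf E_y\mathbf H(U_y)&=\mathbf H(U)+\mathbf H(U'),\\
D(U+U')+\mathbf E_yD(U_y)&\le D(U)+D(U'),\\
\rho(U+U';W)+\mathbf E_y\rho(U_y;W)&\le\rho(U;W)+\rho(U';W)+8D(U').
\end{aligned}$$

*Proof.* The first line is the chain rule, and the second follows from (5). For the third, let $U''$ be a copy of $U'$, with $U,U',U'',W$ independent. Then
$$\mathbf H(W+U\mid U+U')=\mathbf H(W+U)+\mathbf H(W-U')-\mathbf I(W+U;W-U')-\mathbf H(U+U')$$
and
$$\mathbf I(W+U;W-U')\ge\mathbf I(W+U+U'';W-U')\ge\mathbf H(W+U+U')-\mathbf H(U+U'+U'').$$
So the left side of the third line is at most $\rho(U;W)+\rho(-U';W)+\rho(U';U')$. Now use Lemma 5(b) and (6). ∎

## 3. Integer multipliers

Put
$$\Pi_{u,v}(T)=\prod_{u<k\le v}(1-T^k).$$
These products can have exponentially large coefficients. The next lemma gives a full-rank family of integer multipliers, each of which makes all the products small at once. Full rank is essential in the application.

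**Lemma 7.** *For every $n\ge2$ there are $N\le n^{O(1)}$ and linearly independent $P_1,\dots,P_N\in\mathbb Z[T]$, of degree less than $N$, with the following property. For all $i$ and all $0\le u\le v\le n$, the coefficients of $P_i\Pi_{u,v}$ have absolute value at most $\exp(O(\log^2n))$.*

*Proof.* Identify $\theta\in\mathbb R/\mathbb Z$ with $T=e(\theta)$, and write $\|x\|$ for the distance to the nearest integer.

**Step 1: a majorant.** Put
$$\tau=1-\frac1n,\qquad w(x)=\min(\|x\|^{-1},16n^2\|x\|),\qquad \Omega(\theta)=1+\sum_{k\ge1}\frac{\tau^k}{k}\,w(k\theta).$$
The sum $\sum_{u<q\le v}\cos2\pi qx$ is nonnegative when $\|x\|\le1/(4n)$, and is always at least $-\|x\|^{-1}$. Hence it is at least $-w(x)$. For $|z|=1$ we have $|1-z|\le\tau^{-1/2}|1-\tau z|$. Expanding $\log|1-\tau z|$ therefore gives
$$|\Pi_{u,v}|\le e^{\Omega}\quad\text{on the unit circle}. \tag{7}$$
The function $\Omega$ is even and $16n^3$-Lipschitz. It satisfies $1\le\Omega\le1+4n\log n$ and $\int\Omega\ll\log^2n$.

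The mean of $w$ over the reduced fractions with denominator $q$ is at most
$$\frac{2q}{\varphi(q)}\sum_{a\le q,\ (a,q)=1}\frac1a\le2\prod_{\ell\le q,\ \ell\text{ prime}}(1-1/\ell)^{-1}\ll\log2q .$$
Multiplication by $k$ maps these fractions uniformly onto those with denominator $q/(q,k)$. Thus
$$\text{the mean of }\Omega\text{ over the primitive }q\text{th roots of unity is }O(\log n\,\log2q). \tag{8}$$

Define the norm $\|F\|_*=\big(\int|F|^2e^{2\Omega}\big)^{1/2}$. Let $\mathcal L_N$ be the lattice of integer polynomials of degree less than $N$, with this norm. By (7), it suffices to bound the last successive minimum of $\mathcal L_N$.

**Step 2: one short vector.** The Gram determinant of $\mathcal L_N$ is a Toeplitz determinant with symbol $e^{2\Omega}$. By the strong Szegő theorem [18, Chapter 6], its ratio to $\exp(2N\int\Omega)$ increases with $N$ to the limit
$$\exp\Big(4\sum_{k\ge1}k|\widehat\Omega(k)|^2\Big)\le\exp(O(n^6)).$$
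Minkowski's theorem in dimension $n^6$ now gives a nonzero $P_0\in\mathbb Z[T]$ with
$$\deg P_0<n^6,\qquad \|P_0\|_*\le\exp(O(\log^2n)).$$
We may assume $P_0(0)\neq0$.

Take $N=n^{C_1}$, where $C_1$ is a large absolute integer. The implied constants in Steps 3 and 4 do not depend on $C_1$. Let $\Lambda$ be a nonzero vector of the dual lattice of $\mathcal L_N$, with norm $\sigma$. Thus $\Lambda$ is a linear functional that is integral on $\mathcal L_N$, and $|\Lambda(F)|\le\sigma\|F\|_*$ for all complex $F$ of degree less than $N$. We shall prove
$$\sigma\ge\exp(-O(\log^2n)). \tag{9}$$
The product of the last minimum of a rank $N$ lattice and the first minimum of its dual is at most $N$ [1]. So (9) proves the lemma.

**Step 3: reduction to roots of unity.** We may assume $\sigma<1/\|P_0\|_*\le1$. By integrality, $\Lambda$ vanishes on every $T^mP_0$ of degree less than $N$. Extend $\Lambda$ to $\mathbb C[T]$ by reduction modulo $P_0$. The largest ideal in its kernel is generated by a primitive $g\in\mathbb Z[T]$ dividing $P_0$, of degree $d$ with $1\le d<n^6$. The coefficients of $g$ are bounded by $2^d$ times the Mahler measure of $P_0$, and hence by $\exp(n^{O(1)})$.

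For a root $\alpha$ of $g$, put $\gamma_\alpha=\Lambda(g/(T-\alpha))$. For every polynomial $B$,
$$\Lambda\big(Bg/(T-\alpha)\big)=B(\alpha)\gamma_\alpha. \tag{10}$$
The choice of $g$ therefore forces $\gamma_\alpha\ne0$.

Take $B=1$ and $B=T^m$ in (10), with $m=\lfloor N/2\rfloor$. For $k<N$, the number $\Lambda(T^k)$ is an integer of size at most $e^{\max\Omega}$. Hence both $\gamma_\alpha$ and $\alpha^m\gamma_\alpha$ are values at $\alpha$ of integer polynomials of degree less than $d$, with coefficients at most $\exp(n^{O(1)})$. These polynomials do not depend on $\alpha$. Taking the quotient, we find that the logarithmic Weil height satisfies
$$(m-2d)\operatorname{ht}(\alpha)\le n^{O(1)}.$$
By Dobrowolski's theorem [9], a nonzero algebraic number of degree at most $d$ is either a root of unity or has height $\gg d^{-2}$. So for large $C_1$, every root of $g$ is a root of unity. We may then take $g$ monic. Its roots have orders at most $n^{O(1)}$, and distinct roots are at distance at least $n^{-O(1)}$.

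**Step 4: the product formula.** Write $g=(T-\alpha)^{v_\alpha}g_\alpha$ with $g_\alpha(\alpha)\ne0$. Choose $\delta=n^{-O(1)}$, with $\delta\le1/d$, so small that on each arc $|T-\alpha|\le\delta$ of the unit circle,
$$|g_\alpha(T)|\le2|g_\alpha(\alpha)|,\qquad \Omega(T)\le\Omega(\alpha)+1 .$$
In (10), take
$$B(T)=\Big(\frac1E\sum_{0\le k<E}(T/\alpha)^k\Big)^E,\qquad E\ge4/\delta .$$
Then $B(\alpha)=1$, $|B|\le1$ on the circle, and $|B|\le2^{-E}$ off the arc. Off the arc we also have $|g/(T-\alpha)|e^\Omega\le\exp(n^{O(1)})$, whereas $\delta^{v_\alpha-1}|g_\alpha(\alpha)|\ge\exp(-n^{O(1)})$. So for a suitable $E=n^{O(1)}$, and $C_1$ large enough that $E^2+d\le N$,
$$|\gamma_\alpha|\le6\sigma\,\delta^{v_\alpha-1}|g_\alpha(\alpha)|\,e^{\Omega(\alpha)}. \tag{11}$$

Consider the confluent Vandermonde matrix with rows $\big(\binom mk\alpha^{m-k}\big)_{0\le m<d}$, for $0\le k<v_\alpha$. Its determinant has squared modulus $\prod_\alpha|g_\alpha(\alpha)|^{v_\alpha}$. The row indexed by $(\alpha,k)$ has squared norm at most $d^{2k+1}$. Hadamard's inequality gives
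$$\prod_\alpha|g_\alpha(\alpha)|^{v_\alpha}\le\prod_\alpha d^{\,v_\alpha^2}.$$
The number $\prod_\alpha\gamma_\alpha^{v_\alpha}$ is a nonzero rational integer. Using (11), $\delta d\le1$ and (8), we obtain
$$1\le\prod_\alpha\big(6\sigma d\,e^{\Omega(\alpha)}\big)^{v_\alpha}\le\big(\sigma\exp(O(\log^2n))\big)^d .$$
This proves (9). ∎

## 4. Absorbing large integers

In Sections 4–6 we assume the hypotheses of Theorem 4, with $r$ large. By (2), we have $p\ge e^{s/r}\ge e^{r^2}$ and $t\le r$. We use the following terms.

* A number is *moderate* if its absolute value is at most $\exp(O(\log^2r))$.
* A *word* is a product of moderately many elements of $S\cup S^{-1}$.
* An element of $G$ is *short* if it is a signed sum of moderately many words.
* An integer Laurent polynomial is *small* if its exponents and coefficients are moderate. Its value at a word is short.
* An *admissible sum* is a variable $\sum_l\xi_lX_l$ with moderately many terms, where the $\xi_l$ are short and the $X_l$ are independent copies of $X$.

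All implied constants are absolute, and they are enlarged only a bounded number of times.

**Proposition 8.** *Let $m$ be an integer with $r\le m\le r^{O(1)}$. There is a moderate integer $b\ne0$ such that, for every integer $M$ with $|M|\le2^m$, some admissible sum $W$ satisfies*
$$\rho(bMX;W)\le s/m^5 .$$

Since $p\ge e^{r^2}$, the integer $b$ is a unit in $G$.

*Proof.* Put $j=4r$, $n=jm$, $L=30n$ and $J=4Lm^5$. Then $J\ge Ln$. Call $\lambda\in G^\times$ *generic* if $1-\lambda^k$ is a unit for all $1\le k\le J$. By (2), for every fixed unit $y$,
$$\mathbf P(yh\text{ is not generic})\le tJ^2e^{-s/r}\le e^{-s/(2r)}. \tag{12}$$
Fix a generic $\mu\in S$.

**Step 1: a partition of $M$.** We construct $x_1,\dots,x_L\in\mathbb Z[T^{\pm1}]$ such that
$$M-\sum_{q\le L}x_q(T)\quad\text{and}\quad x_q(T)\,\Pi_{im,lm}(T^q)\quad(0\le i<l\le j)\quad\text{are small}. \tag{13}$$

By Dirichlet's theorem, every $\theta$ satisfies $\|q\theta\|\le1/L$ for some $1\le q\le L$. Let $E_q$ be the set of $\theta$ for which $q$ is the least such integer. Let $\Phi$ be the multiple of $(\cos\pi\theta)^{2L^5}$ with integral one. Its mass outside $\|\theta\|\le L^{-2}$ is at most $4^{-n}$.

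The function $F_q=1_{E_q}*\Phi$ is real and even, so it is a real Laurent polynomial in $T=e(\theta)$, with exponents in $[-L^5,L^5]$. We have $0\le F_q\le1$ and $\sum_qF_q=1$. Moreover, $F_q(\theta)\le4^{-n}$ unless $\|q\theta\|\le2/L$.

If $\|q\theta\|\le2/L$, then $|1-T^{qk}|\le1/2$ for all $k\le n$, and so $|\Pi_{im,lm}(T^q)|\le2^{-m}$. Everywhere else this product is at most $2^n$ in modulus. Therefore, on the whole circle,
$$|MF_q(T)\,\Pi_{im,lm}(T^q)|\le1. \tag{14}$$

Take $P_1,\dots,P_N$ from Lemma 7. The Laurent polynomials
$$T^{a+qNk}P_i(T^q)\qquad(0\le a<q,\ k\in\mathbb Z,\ 1\le i\le N)$$
form a basis of $\mathbb R[T^{\pm1}]$. The expansion of $MF_q$ in this basis involves only $|k|\le n^{O(1)}$. Round its coefficients to the nearest integers, and call the result $x_q$. By Lemma 7, $(x_q-MF_q)\Pi_{u,v}(T^q)$ has moderate coefficients for all $0\le u\le v\le n$, including $u=v$. Together with (14), this proves (13).

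**Step 2: simpler denominators.** Fix $q\le L$, and let $h_0,\dots,h_j$ be independent copies of $h$. Apply Lemma 5(f) to the variables $\Pi_{0,lm}(\mu^q)h_l$, whose coefficients are units. For some $i<j$ we get
$$\rho(h;Y)\le\frac{s}{4r},\qquad\text{where }\ Y=\sum_{l>i}\Pi_{im,lm}(\mu^q)\,h_l .$$
Take $h$ and $Y$ independent. Let $(h',Y')$ be a conditionally independent copy of $(h,Y)$ given $h+Y$. Then $\mathbf I(h;h')\le s/(4r)$.

If $h/h'$ were never generic, then by (12) the joint law of $(h,h')$ would be supported on a set of product measure at most $e^{-s/(2r)}$. This would force $\mathbf I(h;h')\ge s/(2r)$. So there is an outcome in which $\lambda_q=h/h'$ is generic. In that outcome $1-\lambda_q=(Y-Y')/h'$, and (13) shows that $\xi_q=x_q(\mu)(1-\lambda_q)$ is short. Hence, in $G$,
$$M=\xi_0+\sum_{q=1}^L\frac{\xi_q}{1-\lambda_q}, \tag{15}$$
where every $\xi_q$ is short and every $\lambda_q$ is a generic word.

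**Step 3: absorbing the fractions.** Apply Lemma 7 with $J$ in place of $n$. The resulting polynomials have full rank, so one of them, say $P$, satisfies $P(1)\ne0$. Put $b=P(1)$. This integer is moderate and does not depend on $M$.

Apply Lemma 5(f) to the variables $\Pi_{0,l}(\lambda_q)X_l$ for $0\le l\le J$. For some $i<J$,
$$\rho\Big(X;\sum_{l>i}\Pi_{i,l}(\lambda_q)X_l\Big)\le s/J .$$
Multiply both variables by $\zeta_q=\xi_qP(\lambda_q)/(1-\lambda_q)$. For $l>i$, the integer polynomial $P\,\Pi_{i,l}/(1-T)$ is small. So an admissible sum absorbs $\zeta_qX$ at cost at most $s/J$.

The polynomial $(b-P)/(1-T)$ is also small. Thus (15) gives $bM=\zeta_0+\sum_{q\le L}\zeta_q$ with $\zeta_0$ short. The admissible sum $(\zeta_0X)^{(J)}$ absorbs $\zeta_0X$ at cost at most $s/J$. By Lemma 5(d), an admissible sum absorbs $bMX$ at cost at most $(L+1)s/J\le s/m^5$. ∎

## 5. An almost invariant approximate subgroup

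**Proposition 9.** *For every positive integer $Q\le r^{O(1)}$, there are a variable $V$ and an admissible sum $W$ with*
$$\mathbf H(V)\ge\frac s{2r},\qquad D(V)+\rho(V;W)\le\frac sQ .$$

*Proof.* Put $m=24rQ$ and $n=m^4$. Let $X_1,\dots,X_n$ be independent copies of $X$, and write $Z_a=\sum a_iX_i$ for $a\in\mathbb Z^n$. A *vector of level $u$* is a sum of $2^u$ independent, uniformly random standard basis vectors. All such vectors are sampled independently of each other and of the $X_i$.

Let $\mathcal F_j$ consist of $j$ vectors $a$ of each level $0\le u<m$, together with their values $Z_a$. For a fresh vector $a$ of level $u$, put
$$\eta_j(u)=\mathbf H(Z_a\mid a,\mathcal F_j)\in[0,s].$$
This is nonincreasing in $j$. So some $j<m^2$ satisfies $\sum_{u<m}(\eta_j(u)-\eta_{j+1}(u))\le s/m$. Fix this $j$, and write $\eta=\eta_j$ and $\mathcal F=\mathcal F_j$.

For fresh vectors $a,a'$ of level $u<m$, put $\iota(u)=\mathbf I(Z_a;Z_{a'}\mid a,a',\mathcal F)$. Then $\iota(u)\le\eta_j(u)-\eta_{j+1}(u)$, and so $\sum_u\iota(u)\le s/m$. Since $a+a'$ has level $u+1$,
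$$\eta(u+1)=\mathbf H(Z_a+Z_{a'}\mid a,a',\mathcal F)\ge\eta(u)-\iota(u).$$
Since $\mathcal F$ reveals at most $m^3$ values,
$$\eta(0)\ge\frac1n\mathbf H(X_1,\dots,X_n\mid\mathcal F)\ge\mathbf H(X)-\frac sm .$$
Hence $\eta(u)\ge s/r-2s/m$ for all $u\le m$. Choose $u<m$ with $\eta(u+1)-\eta(u)\le s/m$.

At this level, let $V$ be $bZ_a$ conditioned on a value of $(a,a',\mathcal F,Z_a+Z_{a'})$. Averaging over this value, the chain rule and (4) give
$$\mathbf E\,\mathbf H(V)=2\eta(u)-\iota(u)-\eta(u+1)\ge\frac sr-\frac{4s}m,\qquad \mathbf E\,D(V)\le\frac{5s}m .$$
The entries of $a$ are at most $2^m$. For each $a$, Proposition 8 and Lemma 5(d) give an admissible $W_a$ with $\rho(bZ_a;W_a)\le ns/m^5=s/m$. By Lemma 5(e), $\mathbf E\,\rho(V;W_a)\le s/m$. So some value of the conditioning satisfies
$$\mathbf H(V)-Q\big(D(V)+\rho(V;W_a)\big)\ge\frac sr-\frac{4s}m-\frac{6Qs}m\ge\frac s{2r}.$$
Since $\mathbf H(V)\le s$, both assertions follow. ∎

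**Proposition 10.** *Let $Q$ be an integer with $r^2\le Q\le r^{O(1)}$. There are a variable $U$, an admissible sum $W$, a set $S'\subseteq S$ with $\mathbf P(h\in S')\ge2/3$, and $y_0\in S'$, such that $\mathbf H(U)\ge s/(10r)$ and*
$$\rho(U;W),\quad\rho(-U;U),\quad\rho\big((y/y_0)U;U\big)\ \ll\ s/Q\qquad\text{for all }y\in S' .$$

*Proof.* Take $V$ and $W_0$ from Proposition 9, with $Q^4$ in place of $Q$. Let $\nu_u$ be the law of a product of $u$ independent copies of $h^{-1}$.

We first enlarge $W_0$. Fix $0\le u\le Q^2$, and apply Lemma 5(f) to $Q^2+1$ independent copies of $W_0$, multiplied by the inverses of independent samples from $\nu_u$. Averaging over the samples and using Lemma 5(a), we find an admissible sum that absorbs $g^{-1}W_0$ at mean cost at most $s/Q^2$, for $g\sim\nu_u$. Let $W_1$ be the independent sum of these admissible sums over all $u$. By Lemma 5(a,b),
$$\mathbf E_{g\sim\nu_u}\,\rho(V;gW_1)\le2s/Q^2\qquad(0\le u\le Q^2).$$

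For real $\beta$, define
$$F_{u,\beta}(U)=Q^3D(U)+Q\,\mathbf E_{g\sim\nu_u}\rho(U;gW_1)-\beta\,\mathbf H(U),\qquad \phi(u,\beta)=\min_UF_{u,\beta}(U).$$
The minimum exists by compactness. Testing with $V$ gives $-2s\le\phi(u,\beta)\le-s/(4r)$ for $1\le\beta\le2$. The function $\phi$ is concave in $\beta$, with slopes in $[-s,0]$. It is nondecreasing in $u$, because
$$F_{u+1,\beta}(U)=\sum_y\mathbf P(h=y)\,F_{u,\beta}(yU). \tag{16}$$

Average over $0\le u<Q^2$ and $\beta\in\{1+i/Q:0\le i<Q\}$. By telescoping, there is a pair $(u,\beta)$ for which both of the nonnegative quantities
$$\phi(u+1,\beta)-\phi(u,\beta),\qquad 2\phi(u,\beta)-\phi(u,\beta-1/Q)-\phi(u,\beta+1/Q) \tag{17}$$
are at most $3s/Q^2$. Fix this pair, and write $F=F_{u,\beta}$ and $\phi=\phi(u,\beta)$.

Call $U$ *near-optimal* if $F(U)\le\phi+O(s/Q^2)$. In that case $F(U)\le-s/(5r)$, so
$$\mathbf H(U)\ge\frac s{10r},\qquad D(U)\le\frac{2s}{Q^3},\qquad \mathbf E_{g\sim\nu_u}\rho(U;gW_1)\le\frac{2s}Q. \tag{18}$$
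Also,
$$\phi(u,\beta\pm1/Q)\le\phi\mp\mathbf H(U)/Q+O(s/Q^2).$$
By the second bound in (17), any two near-optimal variables therefore have entropies within $O(s/Q)$ of each other.

Suppose that $U$ and $U'$ are independent and near-optimal. Every conditioned variable has $F\ge\phi$, so Lemma 6 gives
$$F(U+U')+\phi\le F(U)+F(U')+8QD(U').$$
By (18), $U+U'$ is near-optimal as well. Consequently
$$\rho(U';U)=\mathbf H(U+U')-\mathbf H(U)\ll s/Q. \tag{19}$$

Let $U_0$ minimise $F_{u+1,\beta}$. By (16), (17) and Markov's inequality, the set
$$S'=\{y\in S:F(yU_0)\le\phi+9s/Q^2\}$$
has probability at least $2/3$. Choose $y_0\in S'$ and put $U=y_0U_0$. The conclusions follow from (6), (18) and (19), with $W=gW_1$ for a suitable word $g$. ∎

## 6. Proof of Theorem 4

Take $U,W,S',y_0$ from Proposition 10. We choose $Q$ below.

**Generating the ring.** Consider formulas built by addition and multiplication from the elements of $y_0^{-1}S'\cup\{-1\}$. The *size* of a formula is its number of inputs, counted with repetition. We claim that every element of $G$ is the value of a formula of size at most $r^{C_0}$, where $C_0$ is absolute and independent of $Q$.

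We use the quotient set argument of [10]. Let $A\subseteq\mathbb F_p$ with $|A|\ge2$, and let $\mathcal R=(A-A)/((A-A)\setminus\{0\})$.

* If $\mathcal R\ne\mathbb F_p$, choose $\xi\in(\mathcal R+1)\setminus\mathcal R$. Then $|A+\xi A|=|A|^2$.
* If $\mathcal R=\mathbb F_p$, averaging gives $\xi\in\mathcal R$ for which $a_1+\xi a_2=a_3+\xi a_4$ has at most $|A|^2+|A|^4/p$ solutions in $A$. By Cauchy–Schwarz, $|A+\xi A|\ge\frac12\min(|A|^2,p)$.

After clearing the denominator of $\xi$, formulas of bounded size in $A\cup\{-1\}$ take at least $\frac12\min(|A|^2,p)$ values. Start with $A=\pi_i(y_0^{-1}S')$, which has at least $\frac23e^{s/r}\ge\frac23p^{1/r}$ elements. After $O(\log r)$ repetitions there are more than $p/2$ values, and one more addition gives all of $\mathbb F_p$. So the set $\mathcal A\subseteq G$ of values of formulas of size at most $r^{O(1)}$ satisfies $\pi_i(\mathcal A)=\mathbb F_p$ for every $i$. It contains $0$, $1$ and $y_0^{-1}S'$.

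For $i\ne j$, there is $\xi_{ij}\in\mathcal A+\mathcal A-\mathcal A$ with $\pi_j\xi_{ij}=0$ and $\pi_i\xi_{ij}\ne0$. Otherwise $\pi_j\xi\mapsto\pi_i\xi$, for $\xi\in\mathcal A$, would be a well-defined additive map of $\mathbb F_p$ fixing $1$, and hence the identity. Then $\pi_i/\pi_j$ would be constant on $S'$, contrary to (2). Now $G=\sum_i\mathcal A\prod_{j\ne i}\xi_{ij}$. Since $t\le r$, the claim follows.

Put $\omega(\xi)=\rho(\xi U;U)$. By Lemma 5(a–d),
$$\omega(\xi\xi')\le\omega(\xi)+\omega(\xi'),\qquad \omega(\xi+\xi')\le\omega(\xi)+\omega(\xi')+2\omega(1).$$
Hence
$$\omega(\xi)\ll r^{C_0}s/Q\qquad\text{for all }\xi\in G. \tag{20}$$

**Absorbing one coordinate.** Choose $i$ with $\mathbf H(\pi_iU)\ge\mathbf H(U)/t\ge(\log p)/(10r)$. Let $\mathcal E$ be the event that $\pi_iU$ takes a value of probability at most $p^{-1/(20r)}$. Since
$$\mathbf H(\pi_iU)\le\log2+\frac{\log p}{20r}+\mathbf P(\mathcal E)\log p,$$
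we have $\mathbf P(\mathcal E)\ge1/(40r)$. Let $\mathbf e_i$ be the $i$th coordinate idempotent of $G$, and put $Y=(\mathbf e_iU\mid\mathcal E)$. Every value of $Y$ has probability at most $p^{-1/(40r)}$. By Lemma 5(e), $\rho(aY;U)\le40r\,\omega(a\mathbf e_i)$ for all $a\in\mathbb F_p$.

Consider $Z=\sum_{l\le40r}a_lY_l$, with independent copies $Y_l$ of $Y$. For uniformly random $a_l\in\mathbb F_p$, its mean collision probability is at most $2/p$. So we can fix the $a_l$ with $\mathbf H(Z)\ge\log p-\log2$. Let $\mathcal U$ be uniform on $\mathbf e_iG$. Then $\rho(\mathcal U;Z)\le\log2$. Take $Q=r^{C_0+5}$, with $C_0$ an integer. By (20) and Lemma 5(b,c),
$$\rho(\mathcal U;W)\le\log2+O(r^{C_0+2}s/Q)\le\frac s{2r^2}.$$

**All coordinates.** Let $W'$ be independent of $W$, and let $\overline{W'}$ be its projection to the other $t-1$ coordinates. Then
$$\mathbf H(W+W')\ge\mathbf H(W+W'+\mathcal U)-\frac s{2r^2}\ge\log p+\mathbf H(\overline{W'})-\frac s{2r^2}.$$
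The hypotheses (2) survive projection with the same $r$ and $s$, and words lift to words. Repeating the construction $t\le r$ times and adding the results, we obtain an admissible sum $W^*$ with $\mathbf H(W^*)\ge\log|G|-s/(2r)$.

**Removing dependencies and signs.** Expand $W^*$ into a moderate number $k$ of terms $\pm g_iX_{l(i)}$, where the $g_i$ are words. By Lemma 5(d,f), it is absorbed at cost at most $s/(4r)$ by the independent sum of the variables $\pm g_iX^{(4rk)}$. Let $A$ be the latter sum with all signs positive. By Lemma 5(a), an independent copy $A'$ satisfies
$$\mathbf H(A-A')\ge\log|G|-\frac{3s}{4r}.$$
The same bound then holds for each $B=A^{(2^j)}$.

The inequality $d[B;B]\le2d[B;-B]$ says that $\mathbf H(B-B')+\mathbf H(B)\le2\mathbf H(B+B')$. So $\delta_j=\log|G|-\mathbf H(A^{(2^j)})$ satisfies
$$\delta_{j+1}\le\frac12\Big(\delta_j+\frac{3s}{4r}\Big).$$
For the least $j$ with $2^j\ge4r$ we get $\delta_j\le s/r$. The variable $A^{(2^j)}$ has the required form. ∎

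## 7. Proofs of Theorems 1 and 2

From now on, put $s=t\log p$ and $r=\lceil C_2t/\epsilon\rceil$, with $C_2$ a large absolute constant. Then $r$ is large enough for Theorem 4, and
$$\epsilon\log p\ge10s/r. \tag{21}$$
The hypotheses of Theorems 2 and 3 also ensure that $s\ge r^3$.

*Proof of Theorem 2.* Apply Theorem 4 with $h$ and $X$ uniform on $\Gamma$. For some $k\le K$, the $k$-fold sumset $B$ of $\Gamma$ has $|B|\ge|G|e^{-s/r}$.

The set $B$ is $\Gamma$-invariant, and the $\Gamma$-orbit of each nontrivial additive character $\psi$ has at least $p^\epsilon$ elements. Parseval's identity gives $|\sum_{x\in B}\psi(x)|\le|G|p^{-\epsilon/2}$. By Fourier inversion and Parseval again, every element of $G$ has at least
$$\frac{|B|^3}{|G|}-|B||G|p^{-\epsilon/2}\ge|B||G|\big(e^{-2s/r}-e^{-5s/r}\big)>0$$
representations as a sum of three elements of $B$. So $3k$ summands from $\Gamma$ suffice, and hence so does any larger number. ∎

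*Proof of Theorem 1.* Start with the group $\mathbb F_p^*$. Whenever some character $x\mapsto x^{n_i}$ is nontrivial on the current group and has image smaller than $p^{\epsilon/t}$, pass to its kernel. This stops after at most $t$ steps, at a subgroup $\Gamma_0$ of index less than $p^\epsilon$. The common kernel of all the characters has index at least $p^\epsilon$, so one of them is nontrivial on $\Gamma_0$.

Group the indices $i$ according to the restriction of $x^{n_i}$ to $\Gamma_0$. Choose a class $I$ with nontrivial restriction, and choose $y\in\mathbb F_p^*$ with $\sum_{i\in I}a_iy^{n_i}\ne0$. For $x\in\Gamma_0$ we have
$$f(yx)=b_0+\sum_\chi b_\chi\chi(x),$$
where $\chi$ runs over the distinct nontrivial restrictions and some $b_\chi$ is nonzero. Apply Theorem 2 to the group $\{(\chi(x))_\chi:x\in\Gamma_0\}$, with $\epsilon/t$ in place of $\epsilon$. This replaces $R$ by at most $R^2$, which affects only the constant $C$. ∎

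## 8. Proof of Theorem 3

For a random element $X$ of a subgroup $\Gamma\le G^\times$, call $\log|\Gamma|-\mathbf H(X)$ its *deficiency*. The next lemma is an entropic form of dependent random choice.

**Lemma 11.** *Let $m\ge32$ be an integer. Suppose that $X$ has deficiency at most $\Delta$ and that $\rho(X;W)\le s/m^3$. Then there are a $\Gamma$-valued $X'$ of deficiency at most $36m\Delta$, a variable $W'$, and a set $B\subseteq\Gamma$ with $|B|\ge\frac14e^{-2\Delta}|\Gamma|$, such that*
$$\rho(X';W')\le s/m,\qquad \rho(-bW';W)\le s/m\quad\text{for all }b\in B .$$

*Proof.* Let $X,X_1,X_2,\dots$ be independent and identically distributed, and put $b_i=X_i/X$. Let $W_1,W_2,\dots$ be independent copies of $W$, independent of all these variables. Define
$$E_i=b_i^{-1}W_i,\qquad \mathcal B_j=(b_1,\dots,b_j),\qquad \mathcal R_j=(E_1-E_i)_{i\le j}.$$
For given values of $\mathcal B_j$ and $\mathcal R_j$, put $X'=(X\mid\mathcal B_j)$ and $W'=(E_1\mid\mathcal B_j,\mathcal R_j)$. We estimate three averages.

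First, $\mathbf H(X\mid\mathcal B_j)\ge(j+1)\mathbf H(X)-j\log|\Gamma|$. So the mean deficiency of $X'$ is at most $(j+1)\Delta$.

Second, $X$ is independent of the $E_i$, $i\le j$, given $\mathcal B_j$. By (3) and Lemma 5(e),
$$\mathbf E\,\rho(X';W')=\mathbf I\big(X;(X+E_i)_{i\le j}\mid\mathcal B_j\big)\le\sum_{i\le j}\mathbf E\,\rho\big((X_i\mid\mathcal B_j);W\big)\le js/m^3 .$$

Third, treating $b_{j+1}$ as a sampled scalar,
$$\mathbf E\,\rho(-b_{j+1}W';W)=\mathbf H(E_1\mid\mathcal B_j,\mathcal R_j)-\mathbf H(E_1\mid\mathcal B_{j+1},\mathcal R_{j+1}).$$
These differences telescope, so one of them, with $1\le j\le8m$, is at most $s/(8m)$.

For this $j$, Markov's inequality lets us fix $\mathcal B_j$ and $\mathcal R_j$ so that all three quantities are at most four times these bounds. Then $B=\{b\in\Gamma:\rho(-bW';W)\le s/m\}$ contains $b_{j+1}$ with conditional probability at least $1/2$. The conditional law of $b_{j+1}$ is that of $X_{j+1}/X'$, which has deficiency at most $\Delta$. Hence
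$$\log|\Gamma|-\Delta\le\log2+\tfrac12\log|B|+\tfrac12\log|\Gamma|,$$
which gives the bound on $|B|$. ∎

We now prove Theorem 3. Let $\Gamma=\{(x^{n_1},\dots,x^{n_t}):x\in\mathbb F_p^*\}$, and put
$$\psi(y)=e\Big(\sum_ia_i\pi_i(y)/p\Big),\qquad \Psi(y)=\frac1{|\Gamma|}\sum_{g\in\Gamma}\psi(gy).$$
Let $\ell=\lceil(\log p)^{c_1}\rceil$, where $c_1>0$ is so small that every quantity $\ell^{O(1)}$ below is at most $(\log p)^{1/3}$. If the constant $c\le c_1$ in Theorem 3 is small enough, then $r\le K\le\ell$. Suppose, for a contradiction, that $|\Psi(1)|\ge e^{-\ell}$. Put
$$m=32\ell^2,\qquad k=m^{81},\qquad J=2k\ell^3,\qquad n=2kJ .$$

**Step 1: a dense variable whose sums do not fill $G$.** For independent uniform $h_i\in\Gamma$, we have $\mathbf E\,\Psi(h_1+\dots+h_n)=\Psi(1)^n$. So with probability at least $\frac12e^{-n\ell}$, the sum lies in
$$\mathcal S=\{y:|\Psi(y)|\ge\tfrac12e^{-n\ell}\}.$$
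Parseval's identity gives $\sum_y|\Psi(y)|^2\le|G|p^{-\epsilon}$. Hence $\log|\mathcal S|\le s-\epsilon\log p+\ell^{O(1)}$.

Let $(Y_1,\dots,Y_n)$ be uniform on the tuples in $\Gamma^n$ whose sum lies in $\mathcal S$. The numbers $\Delta_i=\log|\Gamma|-\mathbf H(Y_i\mid Y_1,\dots,Y_{i-1})$ are nonnegative and have sum at most $2n\ell$. By exchangeability they are nondecreasing, so $\Delta_{n/2}\le4\ell$. Therefore some $i\le n/2-k$ satisfies $\Delta_{i+k}-\Delta_{i+1}\le4\ell/J$.

Condition on $Y_1,\dots,Y_i$. The variables $Y_{i+1},\dots,Y_{i+k}$ then have a common law $\nu$. The mean relative entropy of their joint law with respect to $\nu^{\otimes k}$ is
$$\sum_{l\le k}(\Delta_{i+l}-\Delta_{i+1})\le4k\ell/J=2/\ell^2 .$$
By Pinsker's inequality, the mean total variation distance is at most $1/\ell\le1/r$.

Before conditioning, the mutual information between this block and all the other $Y$'s is at most $2n\ell$. Given those other variables, the block sum lies in a translate of $\mathcal S$. So $\mathbf H(Y_{i+1}+\dots+Y_{i+k})\le\log|\mathcal S|+2n\ell$.

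Two laws on $G$ at total variation distance $\theta$ have entropies within $\theta s+\log2$. Using (21), we obtain
$$\mathbf E\,\mathbf H(\nu^{*k})\le s-8s/r .$$
Thus $\mathbf H(\nu^{*k})\le s-4s/r$ with probability at least $4/r$. The deficiency of $\nu$ has mean at most $4\ell$, so it exceeds $2r\ell$ with probability at most $2/r$. We can therefore choose $X$ of deficiency at most $2r\ell$ such that $W=X^{(k)}$ satisfies
$$\mathbf H(W)\le s-4s/r,\qquad \rho(X;W)\le s/m^{81}. \tag{22}$$

**Step 2: many dilates are absorbed.** Apply Lemma 11 four times in succession, with parameters $m^{27},m^9,m^3,m$. We obtain a variable $X^*$ of deficiency at most $\ell^{O(1)}$, and sets $B_1,\dots,B_4\subseteq\Gamma$ of density at least $\exp(-\ell^{O(1)})$. The four minus signs cancel, and Lemma 5(a,b) gives
$$\rho(gX^*;W)\le5s/m\qquad\text{for all }g\in B_1B_2B_3B_4. \tag{23}$$
By averaging over $y_2,y_3,y_4\in\Gamma$, some set $B=B_1\cap y_2B_2\cap y_3B_3^{-1}\cap y_4B_4^{-1}$ has density at least $\exp(-\ell^{O(1)})$. For a suitable $y\in\Gamma$, we have $yBBB^{-1}B^{-1}\subseteq B_1B_2B_3B_4$.

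We use Sanders's theorem [15, Theorem 1.1]: if $B$ is a finite subset of an abelian group and $|BB|\le L|B|$, then $BBB^{-1}B^{-1}$ contains a proper symmetric coset progression of dimension $O(\log^62L)$ and size at least $\exp(-O(\log^72L))|B|$.

Apply it with $L=|\Gamma|/|B|$, and divide the side lengths of the progression by $\ell$. This gives a symmetric set $S\subseteq\Gamma$ of density at least $\exp(-\ell^{O(1)})$, such that every product of at most $K$ elements of $S$ lies in $BBB^{-1}B^{-1}$.

**Step 3: the contradiction.** Let $h$ be uniform on $S$. The gcd hypotheses give
$$\mathbf P(\pi_ih=a)\le e^{\ell^{O(1)}}p^{-\epsilon},\qquad \mathbf P(\pi_ih=a\,\pi_jh)\le e^{\ell^{O(1)}-\sqrt{\log p}},\qquad \mathbf H(\pi_iX^*)\ge\epsilon\log p-\ell^{O(1)} .$$
So (2) holds for $h$ and $yX^*$. Theorem 4 provides a sum $Z=\sum_lg_lyX_l^*$ of at most $K$ independent terms, with $g_l\in BBB^{-1}B^{-1}$ and $\mathbf H(Z)\ge s-s/r$. By (23) and Lemma 5(c),
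$$\rho(Z;W)\le5Ks/m\le s/r .$$
Hence $\mathbf H(W)\ge s-2s/r$, contradicting (22). Therefore $|\Psi(1)|<e^{-\ell}$, which is the first assertion of Theorem 3. The second is the case $t=1$, $n_1=(p-1)/|\Gamma|$. ∎
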